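\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\BSL}{BSL}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
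\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Undecidability of the Complete Intersection Problem\\ for Affine Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $I$ be an ideal of height $c$ in a polynomial ring of characteristic zero. We show that no algorithm can tell whether $c$ polynomials suffice to generate $I$. This remains true for any fixed $c\geq 3$, in a fixed number of variables, and for ideals known to be prime and locally generated by $c$ elements. The coefficients lie in $\Q$ if $c\geq4$ and in $\Q(\sqrt{-1})$ if $c=3$. The proof encodes Diophantine equations in the group $\K_1$ of a family of plane curves, and it reaches height three by means of motivic homotopy theory. As applications, we obtain the same conclusion for factorial varieties whose singular locus has large codimension, and we rule out computable bounds for the degrees of the $c$ generators.
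\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a field and let $I\subseteq k[X_1,\dots,X_N]$ be an ideal of height $c$. By Krull's height theorem, every generating set of $I$ has at least $c$ elements.

\begin{defn}
The ideal $I$ is a \emph{complete intersection} if it can be generated by $c$ elements. It is a \emph{local complete intersection} if its localization at every prime containing it can be generated by $c$ elements. A $k$-algebra is a \emph{complete intersection} if it is isomorphic to the quotient of some polynomial ring by a complete intersection ideal.
\end{defn}

The \emph{complete intersection problem} asks for an algorithm that receives finitely many generators of $I$ and determines whether $I$ is a complete intersection.

\begin{remark}
Our ideals are not assumed to be homogeneous, and we ask for generators of $I$ itself, not for generators up to radical. The input always has coefficients in a number field. The $c$ generators may be sought over any extension of that field, for instance over $\C$.
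\end{remark}

Many cases of the problem are understood. For homogeneous ideals, a generating set of least size is found by linear algebra. The local condition can be tested with Gr\"obner bases. Kreuzer, Long and Robbiano \cite{KLR} describe the general problem as an important algorithmic task, review the approaches to special classes of ideals, and give algorithms for the local and the strict variants in dimension zero. Ideals of monomial curves are treated in \cite{BGS}.

There are also criteria in terms of the conormal module. By a theorem of Serre combined with the Quillen--Suslin theorem, a local complete intersection of height two is a complete intersection exactly when the line bundle $\wedge^2(I/I^2)$ is trivial \cite{Serre}. Mohan Kumar proved that $I$ and $I/I^2$ need the same number of generators as soon as the latter number is at least $\dim V(I)+2$ \cite{MK}. On the negative side, Boege, Hofer and Kahle recently showed that another elementary property of polynomial ideals, that of containing a trinomial, is undecidable \cite{BHK}. To our knowledge, the complete intersection problem itself has remained open.

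We answer it in the negative. Throughout the paper we fix a recursively enumerable set $\Hs\subseteq\N=\{0,1,2,\dots\}$ which is not recursive, such as the halting set.

\begin{thm}[Theorem \ref{main}]
Let $c\geq3$. Put $k_0=\Q(\sqrt{-1})$ if $c=3$ and $k_0=\Q$ otherwise. There are an integer $N$ and a computable sequence of ideals $I_n\subseteq k_0[X_1,\dots,X_N]$ such that, for every field $k\supseteq k_0$,
\begin{enumerate}
\item $I_nk[X]$ is a prime local complete intersection of height $c$,
\item if $n\in\Hs$, then $I_n$ is generated by $c$ elements,
\item if $n\notin\Hs$, then the algebra $k[X]/I_nk[X]$ is not a complete intersection.
\end{enumerate}
In particular, the complete intersection problem is undecidable.
\end{thm}

The following two results are applications of the construction.

\begin{thm}[Theorem \ref{factorial}]
For every $q$, the complete intersection problem is undecidable for geometrically factorial local complete intersections over $\Q$ whose singular locus has codimension at least $q$.
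\end{thm}

\begin{thm}[Theorem \ref{degrees}]
For some $N$, there is no computable function $b$ such that every complete intersection of height three in $\C[X_1,\dots,X_N]$ that is generated in degrees at most $D$ has three generators of degree at most $b(D)$.
\end{thm}

Our varieties are total spaces of vector bundles over one fixed singular hypersurface, and the obstruction is the class of the bundle in $\K_0$. The main difficulty is to make the base a hypersurface. It is fairly easy to encode a Diophantine equation in the exactness of a $1$-form on a nonreduced scheme, but that construction gives no reason for the scheme to be a local complete intersection. We use the equations of this scheme as deformation parameters of an ordinary multiple point of a plane curve. The total space of the deformation is a hypersurface, and its $\K_1$ remembers which forms were exact.

Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:curves} we construct the family of curves and a sequence of $2\times2$ matrices over it. In Section \ref{sec:ci} we turn the matrices into ideals, prove the main theorem, and derive the applications.

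\section{Preliminaries}\label{sec:prelim}

All rings are commutative, and $k$ denotes a field of characteristic zero. A subscript $k$ indicates extension of scalars. A sequence is \emph{computable} if some algorithm outputs its $n$-th term on input $n$.

\subsection{Motivic Homotopy Theory}

The material of this subsection is needed only for height three. We work in the $\infty$-category of motivic spaces over $k$ \cite{MV}, and we write $[-,-]_{\A^1}$ and $[-,-]_{\A^1,*}$ for free and pointed homotopy classes. There are equivalences
\[
\SL_2\simeq\A^2\setminus0\simeq S^1\wedge\Gm^{\wedge2},\qquad
\SL_3/\SL_2\simeq\A^3\setminus0\simeq S^2\wedge\Gm^{\wedge3}.
\]
Colimits of motivic spaces are universal, that is, they are preserved by base change (\cite{Hoyois}, Proposition 3.15).

\begin{thm}[\cite{Morel}, Chapters 3 and 6]\label{morel}
The sheaf $\pi_1^{\A^1}(\SL_2)$ is $\K_2^{\mathrm{MW}}$, and
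\[
[S^1\wedge\Gm^{\wedge3},\SL_2]_{\A^1,*}\cong\K^{\mathrm{MW}}_{-1}(k)\cong\W(k),
\]
where $\W(k)$ is the Witt group of $k$.
\end{thm}

\begin{thm}[\cite{AHW}, Sections 2--4]\label{affrep}
\leavevmode
\begin{enumerate}
\item The sequence $\SL_3\to\SL_3/\SL_2\to\BSL_2$ is a fiber sequence of motivic spaces.
\item If $X$ is a smooth affine $k$-scheme, then $[X,\SL_2]_{\A^1}$ is the set of morphisms $X\to\SL_2$ modulo homotopies $X\times\A^1\to\SL_2$.
\end{enumerate}
\end{thm}

\subsection{Steinberg Groups and K\"ahler Differentials}

We use the standard facts on $\K_0$, $\K_1$ and $\K_2$ from \cite{Milnor} and \cite{Weibel}, including homotopy invariance for regular rings. For $r\geq3$, let $\St_r(R)$ be the Steinberg group, with generators $x_{ij}(a)$. Let $\E_r(R)$ be its image in $\SL_r(R)$, and let $\K_2(r,R)$ be the kernel of $\St_r(R)\to\E_r(R)$. For an ideal $\fc$, the kernel of $\St_r(R)\to\St_r(R/\fc)$ is normally generated by the $x_{ij}(a)$ with $a\in\fc$. Its image in $\E_r(R)$ is denoted $\E_r(R,\fc)$.

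\begin{thm}[Tits \cite{Tits}; see also \cite{Nica}]\label{tits}
For $r\geq3$, every element of $\E_r(R,\fc^2)$ is a product of elementary matrices $e_{ij}(a)$ with $a\in\fc$.
\end{thm}

If $1+ab$ is a unit, the \emph{Dennis--Stein symbol} $\langle a,b\rangle\in\K_2(3,R)$ is defined. It is an explicit word in the generators $x_{12}(-)$ and $x_{21}(-)$, whose arguments are polynomials in $a$, $b$ and $(1+ab)^{-1}$. These symbols commute with each other and satisfy
\begin{equation}\label{DS}
\langle a,b\rangle\langle-b,-a\rangle=1,\quad
\langle a,b\rangle\langle a,c\rangle=\langle a,b+c+abc\rangle,\quad
\langle a,bc\rangle=\langle ab,c\rangle\langle ac,b\rangle
\end{equation}
in $\K_2(3,R)$ (\cite{DS}, Section 9, and \cite{KMS}).

\begin{defn}
A \emph{split nilpotent pair} $(R,\fn)$ consists of a $\Q$-algebra $R$ and a nilpotent ideal $\fn$ such that the ring map $R\to R/\fn$ has a section. We set
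\[
\K_2(R,\fn)=\ker\big(\K_2(R)\to\K_2(R/\fn)\big),\qquad
D(R,\fn)=\ker\big(\Omega^1_R\to\Omega^1_{R/\fn}\big)/d\fn .
\]
For a pair of $k$-algebras, $D_k(R,\fn)$ is defined in the same way from differentials over $k$.
\end{defn}

The next theorem is due to Maazen and Stienstra. Its second part extends a theorem of Bloch for local rings.

\begin{thm}[\cite{MS}, Section 3]\label{MS}
Let $(R,\fn)$ be a split nilpotent pair.
\begin{enumerate}
\item The abelian group $\K_2(R,\fn)$ is presented by the symbols $\langle a,b\rangle$ with $a$ or $b$ in $\fn$, subject to the relations \eqref{DS} among such symbols.
\item There is a natural isomorphism $\K_2(R,\fn)\cong D(R,\fn)$ which, for $a\in\fn$, sends $\langle a,b\rangle$ to
$\big(a-\tfrac12a^2b+\tfrac13a^3b^2-\cdots\big)\,db$.
\end{enumerate}
\end{thm}

By the first part, sending each symbol to itself defines a natural homomorphism
\[
s:\K_2(R,\fn)\to\K_2(3,R).
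\]

\subsection{Diophantine Sets}

\begin{thm}[Davis--Putnam--Robinson--Matiyasevich \cite{Mat}]\label{DPRM}
There is a polynomial $p$ with integer coefficients such that $n\in\Hs$ if and only if $p(n,m_1,\dots,m_r)=0$ for some $m_1,\dots,m_r\in\N$.
\end{thm}

\begin{defn}
Consider a sequence of systems of equations defined over $\Q$. We say that it \emph{detects $\Hs$} if the $n$-th system is solvable over $\Q$ when $n\in\Hs$, and is solvable over no field of characteristic zero when $n\notin\Hs$.
\end{defn}

\section{Matrices over a Family of Plane Curves}\label{sec:curves}

\subsection{Relatively Exact Forms}

We begin with linear differential equations. The passage from Theorem \ref{DPRM} to such equations by means of Euler operators is well known; see \cite{DL} and \cite{AP}. Expressing derivatives through unknowns in separated variables is also a known device, familiar from the theory of Artin approximation. We need the outcome in a particular shape.

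\begin{lemma}\label{pde}
There are a polynomial ring $\Q[t_1,\dots,t_q]$, a matrix $(M_{ja})$ over it, and indices $i(j)$ such that the $j$-th row does not involve $t_{i(j)}$, with the following property. For a computable sequence of vectors of polynomials $(f^{(n)}_j)_j$, the systems
\begin{equation}\label{sys1}
\sum_aM_{ja}\frac{\partial\gamma_a}{\partial t_{i(j)}}=f_j^{(n)}\qquad\text{for all }j,
\end{equation}
in unknown polynomials $\gamma_a$, detect $\Hs$.
\end{lemma}

\begin{proof}
Let $p$ be as in Theorem \ref{DPRM} and let $x=(x_0,\dots,x_r)$. Write
\[
\Theta=p(x_0\partial_0,\dots,x_r\partial_r)=\sum_{|\beta|\leq o}d_\beta(x)\,\partial^\beta/\beta!\,.
\]
Since $\Theta x^m=p(m)x^m$, the kernel of $\Theta$ on $k[x]$ is spanned by the monomials $x^m$ with $p(m)=0$. Hence $n\in\Hs$ if and only if some $u\in k[x]$ satisfies $\Theta u=0$ and $u(x_0,1,\dots,1)=x_0^n$.

Take a second set of variables $y=(y_0,\dots,y_r)$ and consider the equations
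\begin{gather*}
u-\sum_{|\beta|\leq o}(y-x)^\beta u_\beta-\sum_{|\beta|=o+1}(y-x)^\beta v_\beta=0,\\
\sum_{|\beta|\leq o}d_\beta u_\beta=0,\qquad u-\sum_{i=1}^r(y_i-1)w_i=y_0^n,
\end{gather*}
with unknowns $u\in k[y]$, $u_\beta\in k[x]$ and $v_\beta,w_i\in k[x,y]$. By Taylor's formula, the first equation can be solved for the $v_\beta$ exactly when $u_\beta=(\partial^\beta u)(x)/\beta!$ for all $\beta$. So these systems detect $\Hs$. They have the form $\sum_aM_{ja}\Gamma_a=f_j^{(n)}$, where certain unknowns $\Gamma_a$ are required not to involve certain variables.

Adjoin a variable $z$. Impose the equations $\sum_aM_{ja}\,\partial\gamma_a/\partial z=f_j^{(n)}$, together with $\partial\gamma_a/\partial t=0$ for each variable $t$ that $\Gamma_a$ may not involve. This is a system of the form \eqref{sys1}. A solution $\Gamma$ of the old system gives the solution $\gamma=z\Gamma$ of the new one, and a solution $\gamma$ gives $\Gamma=(\partial\gamma/\partial z)|_{z=0}$.
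\end{proof}

\begin{lemma}\label{pfaff}
There are a polynomial ring $O$ over $\Q$, a $v\times w$ matrix $L$ over $O$ whose first $v$ columns form the identity matrix, and a computable sequence $\eta_n\in(\Omega_O^1)^v$, such that the equations $L\,d\gamma=\eta_n$ in the unknown $\gamma\in O^w$ detect $\Hs$.
\end{lemma}

\begin{proof}
Adjoin a new variable $t_0$ to the ring of Lemma \ref{pde}. Introduce new unknowns $b_j$ and $e_{ji}$, where $1\leq i\leq q$ and $i\neq i(j)$. Replace the $j$-th equation of \eqref{sys1} by
\begin{equation}\label{sys2}
db_j+t_0\sum_aM_{ja}\,d\gamma_a+\sum_{i\neq 0,i(j)}t_i\,de_{ji}=t_0f_j^{(n)}dt_{i(j)}.
\end{equation}
The unknowns $b_j$ supply the identity block.

Suppose that \eqref{sys2} holds. Apply $d$ and take the coefficient of $dt_0\wedge dt_{i(j)}$. Since $M_{ja}$ does not involve $t_{i(j)}$, we obtain the $j$-th equation of \eqref{sys1}. Setting $t_0=0$ gives a solution in the original ring. Conversely, a solution of \eqref{sys1} extends to a solution of \eqref{sys2} by
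\[
e_{ji}=t_0\sum_aM_{ja}\frac{\partial\gamma_a}{\partial t_i},\qquad b_j=-\sum_{i\neq0,i(j)}t_ie_{ji}.\qedhere
\]
\end{proof}

To replace the vector $\gamma$ by a single function, we use the failure of the Poincar\'e lemma on nonreduced schemes. The following type of example goes back to Reiffen \cite{Reiffen}.

\begin{lemma}\label{reiffen}
For each $w$ there are a finite-dimensional local algebra $\Lambda=\Q\oplus\fm$ and linearly independent elements $\epsilon_1,\dots,\epsilon_w\in\fm$ such that $\fm\epsilon_a=0$ and $d\epsilon_a=0$ in $\Omega^1_\Lambda$.
\end{lemma}

\begin{proof}
Let $F=x^5+y^5+x^2y^2$, and let $\Lambda_1=\Q\oplus\fm_1$ be the quotient of $\Q[x,y]$ by the ideal $(F_x,F_y,xF,yF)+(x,y)^6$. Then $\fm_1F=0$ and $dF=0$. Consider the linear form on $\Q[x,y]$ with value $5$ on $x^2y^2$, value $-2$ on $x^5$ and on $y^5$, and value $0$ on all other monomials. It vanishes on the ideal and takes the value $1$ on $F$. Thus $F\neq0$ in $\Lambda_1$.

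Let $\Lambda=\Q\oplus\fm_1^{\oplus w}$, where distinct copies of $\fm_1$ multiply to zero, and let $\epsilon_a$ be the image of $F$ under the $a$-th inclusion $\Lambda_1\to\Lambda$.
\end{proof}

\begin{defn}
Let $T$ be a polynomial ring over $\Q$ and let $\lambda_1,\dots,\lambda_l\in T$. The space of \emph{relatively exact} forms over $k$ is
\[
\cE_k=dT_k+\sum_{a=1}^lT_k\,d\lambda_a\subseteq\Omega^1_{T_k/k}.
\]
\end{defn}

\begin{prop}\label{exact}
There are $T$ and $\lambda_1,\dots,\lambda_l$ as above and a computable sequence $\omega_n\in\Omega_T^1$ such that $\omega_n\in\cE_\Q$ if $n\in\Hs$, and $\omega_n\notin\cE_k$ for every $k$ if $n\notin\Hs$.
\end{prop}

\begin{proof}
Take $O$, $L$, $\eta_n$ from Lemma \ref{pfaff} and $\Lambda$ from Lemma \ref{reiffen}. Identify $O^w$ with $\sum_aO\epsilon_a\subseteq\Lambda\otimes O$. Since $\fm\epsilon_a=0$, the submodule $J=\ker(L:O^w\to O^v)$ is an ideal of $\Lambda\otimes O$. Put $C=(\Lambda\otimes O)/J$.

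Let $\omega_n=(\eta_n,0)\in(\Omega^1_O)^w$, and write $\omega_n=\sum_i\omega_{n,i}\,dt_i$ with $\omega_{n,i}\in O^w$. We view it as a form on $\Lambda\otimes O$. As $L\omega_n=\eta_n$, the equation $L\,d\gamma=\eta_n$ for $\gamma\in O_k^w$ is equivalent to
\begin{equation}\label{cong}
\partial\gamma/\partial t_i-\omega_{n,i}\in J_k\qquad\text{for all }i.
\end{equation}
We claim that \eqref{cong} is solvable if and only if $\omega_n$ is exact in $\Omega^1_{C_k/k}$.

If \eqref{cong} holds, then $\omega_n=d\gamma$ in $\Omega^1_{C_k/k}$, because $d\epsilon_a=0$. Conversely, suppose that $\omega_n$ is exact. The kernel of $\Omega^1_{\Lambda\otimes O_k/k}\to\Omega^1_{C_k/k}$ is $J_k\Omega^1+dJ_k$. Hence $d\gamma-\omega_n\in J_k\Omega^1$ for some $\gamma\in\Lambda\otimes O_k$. Taking the coefficient of $dt_i$ gives \eqref{cong} for this $\gamma$. Now apply an $O_k$-linear extension of a linear projection $\Lambda\to\sum_a\Q\epsilon_a$. It commutes with $\partial/\partial t_i$ and fixes $J_k$ and $\omega_{n,i}$, so it produces a solution in $O_k^w$. This proves the claim.

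Finally, write $C=T/(\varphi_1,\dots,\varphi_u)$, where $T$ is a polynomial ring over $O$, and lift $\omega_n$ to $\Omega^1_T$ using fixed lifts of the $\epsilon_a$. Let $\lambda_1,\dots,\lambda_l$ be the list of all $\varphi_j$ and all $t\varphi_j$, where $t$ runs through the variables of $T$. The $d\lambda_a$ generate the same module as the forms $d\varphi_j$ and $\varphi_j\,dt$, namely the kernel of $\Omega^1_{T_k/k}\to\Omega^1_{C_k/k}$. So $\cE_k$ is the preimage of $dC_k$, and we conclude by Lemma \ref{pfaff}.
\end{proof}

\subsection{The Family of Curves}

We keep $T$, $\lambda_a$ and $\omega_n$ from Proposition \ref{exact}, and we now write $t_i$ for all the variables of $T$. Set
\[
e=l+2,\qquad m=2e+2,\qquad\lambda_0=1,\qquad\lambda_a=0\quad(l<a<m).
\]
For the integers $0\leq a<m$, let $\phi_a=ax+\lambda_ax^{e+1}\in T[x]$. Our family is given by
\[
f=\prod_{a=0}^{m-1}(y-\phi_a),\qquad A=T[x,y]/(f).
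\]
Restriction to the branches $y=\phi_a$ embeds $A$ in $B=T[x]^m$. In the $T[x]$-basis $1,y,\dots,y^{m-1}$ of $A$, this embedding is a Vandermonde matrix with determinant
\[
\Delta=\prod_{a<b}(\phi_b-\phi_a)=x^\nu\delta,\qquad\nu=\binom m2,
\]
where $\delta$ is congruent to a nonzero integer modulo $x$. Therefore the ideal $\fc=\Delta B$ of $B$ is contained in $A$. Since $x$ and $\delta$ are comaximal in $T[x]$, we have compatible decompositions
\[
A/\fc^2=A'\times A'',\qquad B/\fc^2=B'\times B''.
\]
Here $B'=B/x^{2\nu}B$, and $A'$ is the image of $A$ in $B'$. Let $\fa=(x,y)A'$. Then
\[
A'=T\oplus\fa,\qquad B'=T^m\oplus xB'
\]
are split nilpotent pairs, and the inclusion respects the splittings.

Write $\Omega=\Omega^1_{T_k/k}$. Using the relations $ux^{j-1}dx=-\frac1jx^j\,du$ for $u\in T_k$, we obtain
\[
D_k(B'_k,xB'_k)=\bigoplus_{j=1}^{2\nu-1}x^j\,\Omega^m,
\]
where $\Omega^m$ denotes a direct sum of $m$ copies of $\Omega$. We call $j$ the \emph{degree}, and we let $\pi_{j,a}(\beta)\in\Omega$ be the component of $\beta$ of degree $j$ on the $a$-th branch. Put $\kappa_a=\prod_{b\neq a}(a-b)^{-1}$. By Lagrange interpolation,
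\begin{equation}\label{lagrange}
\sum_a\kappa_aa^j=0\qquad(0\leq j\leq m-2=2e).
\end{equation}
Set $\rho=\sum_a\kappa_a\pi_{2e,a}$.

The following computation is the core of the paper.

\begin{prop}\label{core}
Suppose that $\beta\in D_k(B'_k,xB'_k)$ has no components of degree less than $2e$. Then $\beta$ lies in the image of $D_k(A'_k,\fa_k)$ if and only if $\rho(\beta)\in\cE_k$.
\end{prop}

\begin{proof}
Let $\theta=x\,dy-y\,dx$. We have
\[
d(x^{i+1}y^j)=(i+j+1)x^iy^j\,dx+jx^iy^{j-1}\theta,
\]
and there is a similar formula with $x$ and $y$ exchanged. Moreover $u\,dq\equiv-q\,du$ modulo exact forms. Hence $D_k(A'_k,\fa_k)$ is spanned by forms of two types: $x^iy^j\eta$ with $\eta\in\Omega$ and $i+j\geq1$, and $ux^iy^j\theta$ with $u\in T_k$.

On the $a$-th branch, $\theta=e\lambda_ax^{e+1}dx+x^{e+2}d\lambda_a$. So, up to terms of degree at least $r+2e$, the restrictions of our forms to this branch are
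\begin{align}
x^iy^j\eta&=\big(a^jx^r+ja^{j-1}\lambda_ax^{r+e}\big)\eta, &r&=i+j\geq1,\label{type1}\\
ux^iy^j\theta&=a^jx^{r+e}\Big(u\,d\lambda_a-\frac e{r+e}\,d(u\lambda_a)\Big), &r&=i+j+2.\label{type2}
\end{align}
Here $0^0=1$, and $ja^{j-1}$ means $0$ when $j=0$. All omitted terms have degree greater than $2e$.

We first prove the ``only if'' direction. Since $e<m$, we can solve a Vandermonde system to find $\kappa'_a\in T$ with
\[
\sum_a\kappa'_aa^j=-\sum_a\kappa_a\,ja^{j-1}\lambda_a\qquad(0\leq j\leq e).
\]
Consider $\rho'=\rho+\sum_a\kappa'_a\pi_{e,a}$. A form \eqref{type1} can have a component of degree $e$ or $2e$ only if $r=e$ or $r=2e$. It is killed by $\rho'$ in both cases: by the choice of the $\kappa'_a$ if $r=e$, and by \eqref{lagrange} if $r=2e$. A form \eqref{type2} has no component of degree $e$, and its components of degree $2e$ belong to $\cE_k$. Hence $\rho'$ maps the image of $D_k(A'_k,\fa_k)$ into $\cE_k$. By hypothesis, $\rho'(\beta)=\rho(\beta)$.

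We turn to the ``if'' direction. For $r>2e$ the vectors $(a^j)_a$ with $0\leq j\leq r$ span $\Q^m$. By \eqref{type1} and descending induction on the degree, the image therefore contains everything of degree greater than $2e$. For $r=2e$ these vectors span the hyperplane of $\Q^m$ defined by the $\kappa_a$. So the image also contains the kernel of $\rho$ on $x^{2e}\Omega^m$.

It remains to realize each element of $\cE_k$ as $\rho(\beta')$, with $\beta'$ in the image and without components of degree less than $2e$. We use \eqref{type2} with $r=e$, where $j$ ranges over $0,\dots,l$. Fix $0\leq b\leq l$. There is a polynomial of degree at most $l$ which equals $1$ at $b$ and vanishes at the other points of $\{0,\dots,l\}$. Since $\lambda_a=0$ for $a>l$, the corresponding linear combination $\beta'$ of the forms \eqref{type2} satisfies
\[
\rho(\beta')=\kappa_b\big(u\,d\lambda_b-\tfrac12d(u\lambda_b)\big).
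\]
Taking $b=0$ gives all of $dT_k$. Taking $b=1,\dots,l$ then gives the rest of $\cE_k$.
\end{proof}

\begin{remark}
The form $\theta$ vanishes on the lines $y=ax$, so its restriction measures the failure of the curve to be homogeneous. Zariski used forms of this kind to characterize quasi-homogeneous plane branches \cite{Zariski}. The choice $\lambda_0=1$ is what makes all exact forms on the base appear in Proposition \ref{core}.
\end{remark}

\subsection{Construction of the Matrices}

We pass from forms to matrices by a Mayer--Vietoris argument for $A\subseteq B$. The link between $\K_1$ of a singular curve and differentials is classical; see \cite{Krusemeyer}. Excision can fail for $\K_1$, and we avoid this issue in the usual way by working modulo $\fc^2$.

\begin{thm}\label{matrices}
There is a computable sequence $g_n\in\SL_2(A)$ such that
\begin{enumerate}
\item if $n\in\Hs$, then $g_n\oplus1\in\E_3(A)$,
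\item if $n\notin\Hs$, then the class of $g_n$ has infinite order in $\K_1(A_k)$ for every $k$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\omega_n=\sum_iu_i\,dt_i$, and let $\mathbf 1_0\in B'$ be the idempotent of the branch $a=0$. Put
\[
\xi=\prod_i\langle x^{2e}u_i\mathbf 1_0,\,t_i\rangle\in\K_2(B',xB').
\]
By Theorem \ref{MS}, $\xi$ corresponds to an element $\beta\in D(B',xB')$ which equals $x^{2e}\mathbf 1_0\,\omega_n$ up to terms of degree at least $4e$. In particular, Proposition \ref{core} applies to $\beta$, and $\rho(\beta)=\kappa_0\omega_n$.

The pairs $(A/\fc^2,\fa\times0)$ and $(B/\fc^2,xB'\times0)$ are also split nilpotent, with the same relative groups as $(A',\fa)$ and $(B',xB')$. So $s(\xi)\in\K_2(3,B/\fc^2)$ is defined, and it is an explicit word in $x_{12}(-)$ and $x_{21}(-)$. Lift this word letter by letter to $\tilde\xi\in\St_3(B)$. Its image in $\SL_3(B)$ has the form $g_n\oplus1$ with $g_n\equiv1$ modulo $\fc^2$. As $\fc\subseteq A$, we have $g_n\in\SL_2(A)$. Each of these steps is effective, and Lagrange interpolation expresses the entries of $g_n$ as elements of $T[x,y]$.

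Suppose that $n\in\Hs$. By Propositions \ref{exact} and \ref{core} and Theorem \ref{MS}, $\xi$ is the image of some $\zeta\in\K_2(A',\fa)$. Lift $s(\zeta)\in\K_2(3,A/\fc^2)$ to $\tilde\zeta\in\St_3(A)$. Since $s$ is natural, $\tilde\xi$ and $\tilde\zeta$ have the same image in $\St_3(B/\fc^2)$. Therefore
\[
g_n\oplus1\in\E_3(B,\fc^2)\cdot\E_3(A).
\]
By Theorem \ref{tits}, $\E_3(B,\fc^2)\subseteq\E_3(A)$. This proves the first statement.

Now suppose that $g_n^j$ is trivial in $\K_1(A_k)$ for some $j\geq1$. Lift it to an element $\gamma$ of the stable group $\St(A_k)$. Since $g_n\equiv1$ modulo $\fc^2$, the image $\zeta$ of $\gamma$ in $\St(A'_k)$ lies in $\K_2(A'_k)$. Also $\chi=\tilde\xi^j\gamma^{-1}$ lies in $\K_2(B_k)$, which equals $\K_2(T_k^m)$ by homotopy invariance. Thus, in additive notation, $j\xi=\chi+\zeta$ in
\[
\K_2(B'_k)=\K_2(T_k^m)\oplus\K_2(B'_k,xB'_k).
\]
Projecting to the second summand shows that $j\xi$ comes from $\K_2(A'_k,\fa_k)$. Apply Theorem \ref{MS}, and then pass from absolute differentials to differentials over $k$. We find that $j\beta$ comes from $D_k(A'_k,\fa_k)$. By Proposition \ref{core}, $j\kappa_0\omega_n\in\cE_k$, and hence $n\in\Hs$.
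\end{proof}

\section{Complete Intersections in Affine Space}\label{sec:ci}

\subsection{General Theory}

We first explain how a projective module over a hypersurface gives an ideal. Let $S$ be a polynomial ring over $k$, let $h\in S$ be irreducible, and let $R=S/(h)$. Let $\varepsilon\in\Mat_q(R)$ be an idempotent whose image $P$ has rank $r$. Choose a lift $\tilde\varepsilon\in\Mat_q(S)$ and put
\[
I(\varepsilon)=\Big(h,\ \sum_i\tilde\varepsilon_{i1}Y_i,\ \dots,\ \sum_i\tilde\varepsilon_{iq}Y_i\Big)\subseteq S[Y_1,\dots,Y_q].
\]

\begin{lemma}\label{ideal}
\leavevmode
\begin{enumerate}
\item $I(\varepsilon)$ is a prime local complete intersection of height $r+1$.
\item If $P$ is free, then $I(\varepsilon)$ is generated by $r+1$ elements.
\item If the algebra $S[Y]/I(\varepsilon)$ is a complete intersection, then $P$ is stably free.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $I=I(\varepsilon)$. The quotient $S[Y]/I$ is $\Sym_R(R^q/P)$. Since $R^q/P$ is projective, this is a domain of dimension $\dim R+q-r$. Over any affine open subset of $\operatorname{Spec}S$ on which $P$ becomes free, $I$ is generated by $h$ and the linear forms given by a basis of $P$. This proves the first two statements.

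The conormal modules of two presentations of the same algebra are stably isomorphic (\cite{Stacks}, Tag 00S5), and the conormal module of a complete intersection ideal is free. So the hypothesis of the third statement implies that $I/I^2$ is stably free. Hence $I/(h,Y)I$ is a stably free $R$-module. The ideal $I$ is homogeneous in $Y$ and is generated in degrees $0$ and $1$, where its components are $hS$ and the preimage of $P$ in $S^q$. Therefore $I/(h,Y)I\cong R\oplus P$.
\end{proof}

Next we construct the hypersurface. With $f$ and $A$ as in Section \ref{sec:curves}, put
\[
S_0=T[x,y],\qquad S=S_0[z,w],\qquad h=w^2-fw-f^3z,\qquad R=S/(h).
\]
The polynomial $h$ is linear in $z$ with coprime coefficients, so it is irreducible over every $k$. The substitution $w=f\sigma$ identifies $R$ with the subring $S_0[z]\oplus S_0[z]f\sigma$ of
\[
\tilde R=S_0[z,\sigma]/(\sigma^2-\sigma-fz).
\]
Evaluation at $\sigma=0$ and $\sigma=1$ gives $\tilde R/f\tilde R=A[z]\times A[z]$. We write $v_0$ and $v_1$ for the two residues of an element, a vector or a matrix $v$ over $\tilde R$. Then $R=\{v\in\tilde R: v_0=v_1\}$.

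For $g\in\SL_r(A_k)$, Milnor patching (\cite{Milnor}, Section 2) gives the $R_k$-module
\[
P(g)=\{v\in\tilde R_k^r: v_1=gv_0\}.
\]

\begin{lemma}\label{patch}
\leavevmode
\begin{enumerate}
\item If some $G\in\GL_r(\tilde R_k)$ has $G_0=1$ and $G_1=g$, then $P(g)$ is free. If $g\in\E_r(A_k)$, such a $G$ exists in $\E_r(\tilde R_k)$.
\item $P(g)$ is isomorphic to the image of an idempotent $\varepsilon(g)\in\Mat_{2r}(R_k)$ of rank $r$, which can be computed from $g$.
\item If $P(g)$ is stably free, then $g$ is trivial in $\K_1(A_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, note that $P(g)=G\cdot R_k^r$, and that elementary matrices lift along the surjection $\tilde R_k\to A_k[z]\times A_k[z]$.

By Whitehead's lemma, $g\oplus g^{-1}$ is an explicit product of elementary matrices. So we can compute $G\in\E_{2r}(\tilde R_k)$ with $G_0=1$ and $G_1=g\oplus g^{-1}$. Then $P(g)\oplus P(g^{-1})=G\cdot R_k^{2r}$. The two residues of $\varepsilon(g)=G^{-1}(1_r\oplus0_r)G$ are equal, so this matrix has entries in $R_k$. Its image is isomorphic to $P(g)$, which proves the second statement. Since $G$ is invertible, we also see that $P(g)$ generates $\tilde R_k^r$ over $\tilde R_k$.

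Suppose that $P(g)\oplus R_k^j=P(g\oplus1_j)$ is free. By the last observation, a basis forms the columns of a matrix $G'\in\GL_{r+j}(\tilde R_k)$, and $G'_1=(g\oplus1_j)G'_0$. Now set $z=0$. Since $\tilde R/z\tilde R=S_0\times S_0$, both residues of $G'$ become reductions modulo $f$ of invertible matrices over $(S_0)_k$. Hence the class of $g$ comes from $\K_1((S_0)_k)=k^\times$. As $\det g=1$, this class is trivial.
\end{proof}

Theorem \ref{matrices} and these two lemmas suffice for height at least four. For height three we need modules of rank two, whereas $g_n$ is known to become elementary only in $\SL_3$. We return to $\SL_2$ by a morphism of varieties. Asok, Fasel and Hopkins showed that, over a field which is not formally real, $\SL_2$ is a factor of $\SL_3$ in the motivic homotopy category after inverting $2$ (\cite{AFH}, Theorem 1). We need the following integral statement.

\begin{prop}\label{psi}
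Let $k_0=\Q(\sqrt{-1})$. There is a morphism of $k_0$-varieties $\Psi:\SL_3\to\SL_2$ with $\Psi(1)=1$ such that
\[
[\Psi(g\oplus1)]=4[g]\quad\text{in }\K_1(C)
\]
for every $k_0$-algebra $C$ and every $g\in\SL_2(C)$.
\end{prop}

\begin{proof}
Let $Z=S^1\wedge\Gm^{\wedge3}$, so that $\SL_3/\SL_2\simeq\Sigma Z$. The suspension is the pushout of $*\leftarrow Z\to*$. We pull this pushout back along $\SL_3\to\SL_3/\SL_2$, using Theorem \ref{affrep} and the universality of colimits. This exhibits $\SL_3$ as the homotopy pushout of
\[
\SL_2\xleftarrow{\ b\ }Z\times\SL_2\xrightarrow{\ ab\ }\SL_2,\qquad a=\tau\circ\pr_1,\quad b=\pr_2.
\]
Here $\tau:Z\to\SL_2$ is the pointed clutching map, adjoint to $\Sigma Z\to\BSL_2$, and the left copy of $\SL_2$ maps to $\SL_3$ by the standard inclusion.

We compute in the group $[Z\times\SL_2,\SL_2]_{\A^1,*}$. Since $-1$ is a square in $k_0$, the group $\W(k_0)$ is killed by $2$. So $a^2=1$ by Theorem \ref{morel}.

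A triple commutator in $a$ and $b$ factors through the map
\[
Z\times\SL_2\to X_1\wedge X_2\wedge X_3
\]
given by three projections, where each $X_i$ is $Z$ or $\SL_2$. Two of the three projections coincide, so this map factors through the smash product of an identity map with the reduced diagonal of $Z$ or of $\SL_2$. Both spaces are simplicial suspensions, and therefore their reduced diagonals are null. Thus $a$ and $b$ generate a nilpotent group of class at most two. It follows that $[b,a]^2=[b,a^2]=1$ and
\[
(ab)^4=a^4b^4[b,a]^6=b^4.
\]
Hence the fourth power maps on the two copies of $\SL_2$ glue to a class in $[\SL_3,\SL_2]_{\A^1}$.

By Theorem \ref{affrep}, this class is represented by a morphism $\Psi$, and $\Psi|_{\SL_2}$ is joined to $g\mapsto g^4$ by homotopies $\SL_2\times\A^1\to\SL_2$. Since $k_0[\SL_2]$ is regular, these two matrices have the same class in $\K_1(k_0[\SL_2])$. This is the universal case of the formula. Finally, $\Psi(1)\in\SL_2(k_0)$ is a product of elementary matrices, so we may replace $\Psi$ by $\Psi(1)^{-1}\Psi$.
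\end{proof}

We are ready for the main theorem.

\begin{thm}\label{main}
Let $c\geq3$. Put $k_0=\Q(\sqrt{-1})$ if $c=3$ and $k_0=\Q$ otherwise. There are an integer $N$ and a computable sequence of ideals $I_n\subseteq k_0[X_1,\dots,X_N]$ such that, for every field $k\supseteq k_0$,
\begin{enumerate}
\item $I_nk[X]$ is a prime local complete intersection of height $c$,
\item if $n\in\Hs$, then $I_n$ is generated by $c$ elements,
\item if $n\notin\Hs$, then the algebra $k[X]/I_nk[X]$ is not a complete intersection.
\end{enumerate}
In particular, the complete intersection problem is undecidable.
\end{thm}

\begin{proof}
Take $g_n$ from Theorem \ref{matrices}, and define $g'_n\in\SL_{c-1}(A_{k_0})$ by
\[
g'_n=g_n\oplus1_{c-3}\quad\text{if }c\geq4,\qquad g'_n=\Psi(g_n\oplus1)\quad\text{if }c=3.
\]
The morphism $\Psi$ consists of four polynomials that do not depend on $n$, so the sequence $g'_n$ is computable. Let
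\[
I_n=I(\varepsilon(g'_n))\subseteq S_{k_0}[Y_1,\dots,Y_{2c-2}].
\]
These ideals form a computable sequence in a fixed polynomial ring. Their construction commutes with extension of the field, so the first statement follows from Lemma \ref{ideal}.

Let $n\in\Hs$. By Theorem \ref{matrices} and Lemma \ref{patch}, some $G\in\E_3(\tilde R)$ has residues $1$ and $g_n\oplus1$. The matrix $G\oplus1_{c-4}$ if $c\geq4$, or $\Psi(G)$ if $c=3$, then has residues $1$ and $g'_n$. So $P(g'_n)$ is free, and $I_n$ has $c$ generators by Lemma \ref{ideal}.

Let $n\notin\Hs$. The class of $g'_n$ in $\K_1(A_k)$ is $[g_n]$ or $4[g_n]$, and it is nonzero by Theorem \ref{matrices}. By Lemma \ref{patch}, $P(g'_n)$ is not stably free over $R_k$. The third statement follows from Lemma \ref{ideal}.

An algorithm for the complete intersection problem, applied to the ideals $I_n$, would therefore decide membership in $\Hs$.
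\end{proof}

\begin{remark}
The proof uses singularities and characteristic zero in an essential way. It leaves open the problem for smooth varieties and the problem over finite fields. It also says nothing about height two, or about height three over $\Q$. The obstacle in the last case is that $\W(\Q)$ is not a torsion group.
\end{remark}

\subsection{Some Applications}

\subsubsection{Factorial Varieties}

The hypersurface $h=0$ is not normal. We improve it by replacing $h$ with $uv-h$. The following lemma is an elementary version for $\K_0$ of Kn\"orrer periodicity \cite{Knorrer}.

\begin{lemma}\label{knorrer}
Let $S$, $h$, $R$, $\varepsilon$ and $P$ be as in Lemma \ref{ideal}, and write $\tilde\varepsilon^2-\tilde\varepsilon=hU$ with $U\in\Mat_q(S)$. Then $R'=S[u,v]/(uv-h)$ is factorial, and
\[
\varepsilon'=\begin{pmatrix}1-\tilde\varepsilon&u\\-vU&\tilde\varepsilon\end{pmatrix}\in\Mat_{2q}(R')
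\]
is an idempotent of rank $q$. Its image is stably free if and only if $P$ is stably free.
\end{lemma}

\begin{proof}
The ring $R'/uR'=R[v]$ is a domain and $R'[u^{-1}]=S[u^{\pm1}]$ is factorial. So $R'$ is factorial by Nagata's criterion. Since $U$ commutes with $\tilde\varepsilon$, direct multiplication gives $\varepsilon'^2=\varepsilon'$. The trace of $\varepsilon'$ is $q$.

Let $P'$ be the kernel of the surjection $R'^q\to R[v]^q\xrightarrow{\varepsilon}P[v]$. The module $P[v]$ is a summand of $(R'/uR')^q$, so $P'$ is projective of rank $q$. It is generated by the columns of the first block row of $\varepsilon'$. Hence the image of $\varepsilon'$ surjects onto $P'$, and this surjection is an isomorphism because the ranks agree.

If $P$ is stably free of rank $r$, then $[P[v]]=r[R'/uR']=0$ in $\K_0(R')$. So $P'$ is stably free.

Conversely, if $P'$ is stably free, there is an exact sequence
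\[
0\to R'^j\xrightarrow{\Phi}R'^j\to P[v]\to0.
\]
The matrix $\Phi$ is invertible over $S[u^{\pm1}]$, and its class in $\K_1(S[u^{\pm1}])=k^\times\times u^{\mathbb Z}$ is $\alpha u^i$ for some $\alpha$ and $i$. Since $v$ is a nonzerodivisor on $P[v]$, the reduction $\bar\Phi$ of $\Phi$ modulo $v$ is an injective endomorphism of $R[u]^j$ with cokernel $P$. Its class in $\K_1(R[u^{\pm1}])$ is again $\alpha u^i$. The boundary map $\K_1(R[u^{\pm1}])\to\K_0(R)$ of the fundamental theorem sends a matrix with entries in $R[u]$ to the class of its cokernel (\cite{Weibel}, Section III.3). Therefore $[P]=i[R]$.
\end{proof}

\begin{thm}\label{factorial}
For every $q$ there are $c$, $N$ and a computable sequence of ideals $I_n\subseteq\Q[X_1,\dots,X_N]$ which satisfy the three statements of Theorem \ref{main} and have the following additional property. For every $k$, the ring $k[X]/I_nk[X]$ is factorial and its singular locus has codimension at least $q$.
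\end{thm}

\begin{proof}
Start with the idempotents $\varepsilon(g_n\oplus1)$, and apply Lemma \ref{knorrer} $j$ times, where $j\geq1$ and $2j\geq q$. We obtain a fixed hypersurface ring $R^{(j)}$, factorial over every $k$, with an equation of the form $\sum_{i=1}^j\pm u_iv_i\pm h$. Its singular locus is contained in the subset where all $u_i$ and $v_i$ vanish, which has codimension $2j$.

We also obtain a computable sequence of idempotents over $R^{(j)}$ of fixed size and rank. Their images are stably free if $n\in\Hs$, and are stably free over no $k$ otherwise. Add a fixed identity block so that the rank exceeds $\dim R^{(j)}$. By Bass's cancellation theorem (\cite{Weibel}, Theorem I.2.3), the images are now free for $n\in\Hs$. Lemma \ref{ideal} gives the ideals $I_n$ and the three statements.

The varieties defined by the $I_n$ are total spaces of vector bundles over $\operatorname{Spec}R^{(j)}_k$. Passing to a vector bundle preserves normality, the divisor class group and the codimension of the singular locus.
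\end{proof}

\subsubsection{Degrees of Generators}

For ideal membership, Hermann gave a computable bound on the degrees of the coefficients \cite{Hermann}. No such bound exists for shortest generating sets.

\begin{thm}\label{degrees}
For some $N$, there is no computable function $b$ such that every complete intersection of height three in $\C[X_1,\dots,X_N]$ that is generated in degrees at most $D$ has three generators of degree at most $b(D)$.
\end{thm}

\begin{proof}
Take $N$ and $I_n$ from Theorem \ref{main} with $c=3$, and let $D_n$ be the largest degree of the given generators of $I_n$. Suppose that $b$ exists. Then $n\in\Hs$ if and only if $I_n\C[X]$ is generated by three polynomials of degree at most $b(D_n)$. By Hermann's bound, applied to both inclusions, this is equivalent to the solvability over $\C$ of a finite system of polynomial equations. The system has coefficients in $\Q(\sqrt{-1})$ and can be computed from $n$. Solvability of such systems is decidable, so $\Hs$ would be recursive.
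\end{proof}

\end{document}
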